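\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath,fullpage,tabularx,booktabs,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\ain}{\alpha_{\mathsf{in}}}
\newcommand{\aout}{\alpha_{\mathsf{out}}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\avg}{avg}

\title{Reweighted Spectral $k$-Clustering Beyond the Cheeger Gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Spectral clustering inherits the square root in Cheeger's inequality. For clusters of internal conductance $\ain$ and external conductance $\aout$, its guarantees need $\ain\gtrsim\sqrt{\aout}$. We show that a simple reweighting of the edges removes the square root, at the price of a factor $\sqrt{\log n}$.

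The reweighting repeatedly lengthens each edge according to the distance between the PageRank vectors of its endpoints, and then prunes the graph with one minimum cut. The result satisfies a Buser-type converse to Cheeger's inequality, for all $k$ at once: if the input has $k$ disjoint sets of conductance $\alpha$, then the new $k$-th eigenvalue is $O(\alpha^2\log n)$, and eigenvectors can still be rounded to sparse cuts of the input. We deduce that greedy spectral clustering, with a minimum-cut correction, recovers every cluster up to relative error $O(\aout/\ain)$ once $\ain\ge C\sqrt{\log n}\,\aout$. This condition does not involve $k$, the degrees, the weights or the cluster sizes. We also estimate the $k$-way conductance, with exactly $k$ sets, within a factor $O(\sqrt{\log n\log k})$. For $k=2$ our argument is a short spectral proof of the Arora--Rao--Vazirani approximation bound.
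\end{abstract}

\section{Introduction}

Spectral clustering maps the vertices of a graph into $\mathbb{R}^k$ using $k$ eigenvectors of the Laplacian, and then groups nearby points. Dey, Peng, Rossi and Sidiropoulos~\cite{DPRS} proved that a greedy version of this method approximates any partition whose clusters are well connected inside and poorly connected to each other. They asked how far their separation condition can be weakened, and whether weighted graphs can be handled without a dependence on the lightest edge.

Later work removed the dependence on the degrees and on $k$. One loss has remained. A cluster of internal conductance $\ain$ may have a spectral gap as small as $\ain^2$, while a cut of conductance $\aout$ may have an eigenvalue as large as $\aout$. When $\aout\gg\ain^2$, the bottom eigenvectors can describe the insides of the clusters and miss the cuts between them~\cite{GM}. In this paper we show that the loss comes from the choice of edge weights, and that better weights can be computed without knowing the clusters.

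\paragraph*{Measuring partition quality}
Let $G=(V,E,c)$ be an undirected graph on $n\ge2$ vertices, with positive edge weights and no loops or isolated vertices. Write $d(v)$ for the weighted degree, $\vol(S)=\sum_{v\in S}d(v)$, and $c(S,S')$ for the weight of the edges between disjoint sets. Put $\partial(S)=c(S,V\setminus S)$. The \emph{conductance} of a nonempty set $S$ is $\partial(S)/\vol(S)$. The \emph{$k$-way conductance} $\rho_k$ is the least $\alpha$ for which there are $k$ disjoint nonempty sets of conductance at most $\alpha$.

A partition $\{A_1,\ldots,A_k\}$ of $V$ into nonempty sets is \emph{$(\ain,\aout)$-strong} if, for each $i$ and each $S\subseteq A_i$,
\[
c(S,A_i\setminus S)\ge\ain\min\{\vol(S),\vol(A_i\setminus S)\}
\quad\text{and}\quad
\partial(A_i)\le\aout\vol(A_i).
\]
All volumes are taken in $G$, as in~\cite{SZZ}. In~\cite{DPRS} the internal conductance uses degrees in the induced subgraph. On unweighted graphs the two notions differ by at most the maximum degree.

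\paragraph*{Our contribution}
Our main result (Theorem~\ref{thm:reweight}) turns any graph $G$ and any threshold $\alpha$ into a reweighted subgraph $H$ on which Cheeger's inequality is nearly tight at the scale $\alpha$. For every $k$,
\[
\rho_k\le\alpha\quad\Longrightarrow\quad\lambda_k(H)=O(\alpha^2\log n),
\]
and a nonnegative function with a Rayleigh quotient of this order in $H$ has a level set of conductance $O(\alpha\sqrt{\log n})$ in $G$. The usual bound is $\lambda_k\le2\alpha$. The logarithm in the underlying smoothing lemma is optimal (Proposition~\ref{prop:cube}).

We give two applications. First, greedy clustering in the spectral embedding of $H$ recovers any strong partition with $\ain\ge C\sqrt{\log n}\,\aout$, with an error bound for each cluster (Theorem~\ref{thm:main}). To see the difference, let the clusters be two square grids. The quadratic condition allows $O(1)$ edges between them, whereas ours allows on the order of $\sqrt{n/\log n}$. Second, the eigenvalues of $H$ determine $\rho_k$ within a factor $O(\sqrt{\log n\log k})$ (Corollary~\ref{cor:kway}).

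\paragraph*{Related work}
Strong partitions were introduced by Oveis Gharan and Trevisan~\cite{OT}. The analysis in~\cite{DPRS} assumes $\ain>10(kd_{\max})^{3/2}\sqrt{\lambda_k}$. Peng, Sun and Zanetti~\cite{PSZ}, Sinop~\cite{Sinop}, and Macgregor and Sun~\cite{MS} assume that $\lambda_{k+1}/\aout$ is large, and a constant suffices in~\cite{Sinop}. Expressed in conductances alone, all these conditions require $\ain^2\gtrsim\aout$. Ours is weaker than this when $\ain\ll1/\sqrt{\log n}$.

Linear gaps have so far come from flows and convex relaxations. Arora, Rao and Vazirani~\cite{ARV} approximate $\rho_2$ within $O(\sqrt{\log n})$. Louis and Makarychev~\cite{LM} obtain the factor $O_\eta(\sqrt{\log n\log k})$ for $k$-way partitions, but return only $(1-\eta)k$ parts. Sun, Zhang and Zhou~\cite{SZZ} find a strong partition when $\rho_{k+1}/\rho_k$ exceeds a constant times the ratio of an approximation algorithm that returns exactly $k$ sets. For $k=2$ this gives a gap of order $\sqrt{\log n}$. We know of no earlier spectral algorithm with such a gap, and of no earlier statement of it for general $k$. Reweighted eigenvalues have also been used for vertex expansion~\cite{KLT}, where the square root remains.

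Our proofs borrow several ideas. Buser's converse to Cheeger's inequality~\cite{Buser} holds under a curvature bound, and Ledoux~\cite{Ledoux} derived it from a gradient estimate for the heat semigroup. We obtain a gradient estimate by choosing lengths, with no curvature assumption. Its source is the principle that entropy controls the distance between random walks started at neighboring points~\cite{EK,BDKY}, a relative of the Varopoulos--Carne bound~\cite{Var,Carne}. Multiplicative updates were used to balance the load of electrical flows by Goranci et al.~\cite{GHRSS}, building on~\cite{SRS}. In the rounding step, projecting out the clusters already found follows~\cite{Sinop}, correcting a set by a minimum cut follows Andersen and Lang~\cite{AL}, and our cores resemble the trimmed sets of~\cite{OT,SW}.

\paragraph*{Outline}
Section~\ref{sec:alg} presents the algorithms and states the theorems. Section~\ref{sec:lengths} analyzes the edge lengths. Section~\ref{sec:conc} proves the reweighting theorem and derives spectral concentration from it. Section~\ref{sec:clust} proves the clustering theorem, and Section~\ref{sec:impl} discusses running time. The two remaining proofs are in Appendix~\ref{app}.

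\section{Reweighted Greedy $k$-Clustering}\label{sec:alg}

Throughout, $\Lambda=\ln(n+1)>1$. For $f,g:V\to\mathbb{R}$ let $\ip fg=\sum_vd(v)f(v)g(v)$ and $\norm f^2=\ip ff$. The Euclidean norm of a vector is written $|\cdot|$. Orient the edges arbitrarily, and put $\nabla f(e)=f(u)-f(v)$ for $e=uv$. Given \emph{lengths} $\ell_e\ge1$, define
\[
\TV(f)=\sum_{e}c_e|\nabla f(e)|,\qquad
\En_\ell(f,g)=\sum_e\frac{c_e}{\ell_e}\nabla f(e)\nabla g(e),\qquad
\En_\ell(f)=\En_\ell(f,f).
\]
Let $L_\ell$ be the operator with $\ip f{L_\ell g}=\En_\ell(f,g)$. The matrix $I-L_\ell$ is stochastic. Hence for $t>0$ the matrix $R=(I+tL_\ell)^{-1}$ is stochastic, self-adjoint and positive definite. Its row $R(u,\cdot)$ is the personalized PageRank vector of $u$, with restart probability $1/(1+t)$. For an edge $e=uv$ we set
\[
\delta_e(R)=\sum_{a\in V}|R(u,a)-R(v,a)|\in[0,2].
\]

Our reweighted graph $H$ will consist of a set $V'\subseteq V$ and the weights $c_e/\ell_e$ on the edges inside $V'$. Its vertices keep their original degrees, so the lost weight becomes loops. Let $\En_H$ be the part of $\En_\ell$ coming from edges inside $V'$, and let $L_H$ be the corresponding operator on functions on $V'$. We extend such functions by zero. The eigenvalues of $L_H$ are $\lambda_1(H)\le\lambda_2(H)\le\cdots$, with $\lambda_k(H)=\infty$ for $k>|V'|$.

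\paragraph*{Intuitive description}
If random walks from the two ends of an edge end up in different places, then the edge may lie on a sparse cut. We move its length toward $1+\kappa\delta_e$, for a parameter $\kappa$, and repeat. An entropy bound shows that the average length stays constant. The length may still pile up in a region of small volume and create spurious eigenvectors, so we delete such regions with one minimum cut. This is the procedure in Figure~\ref{fig:reweight}.

The clustering algorithm in Figure~\ref{fig:cluster} embeds the vertices using the first $k$ eigenvectors of $H$. It picks the heaviest small ball, corrects it with a minimum cut in $G$, projects the resulting cluster out of the embedding, and continues.

\begin{figure}[t]
\begin{tabularx}{\textwidth}{X}
\toprule
\textbf{Algorithm: Reweight}\\
\textbf{Input:} graph $G$, threshold $\alpha>0$, pruning parameter $\theta>0$\\
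\textbf{Output:} reweighted graph $H$\\
\midrule
$\kappa=1/(100\alpha\Lambda)$, \quad $t=\Lambda\kappa^2$, \quad $M=1+2\kappa$, \quad $N=\lceil M\ln M\rceil$\\
$\ell^0_e=1$ for all $e$\\
for $j=0,\ldots,N-1$\\
\qquad $R_j=(I+tL_{\ell^j})^{-1}$, \quad $\delta^j_e=\delta_e(R_j)$\\
\qquad $\ell^{j+1}_e=(M\ell^j_e+1+\kappa\delta^j_e)/(M+1)$\\
$\ell_e=1+\frac\kappa N\sum_{j<N}\delta^j_e$, \quad $m(v)=\sum_{e\ni v}c_e\ell_e$, \quad $m(S)=\sum_{v\in S}m(v)$\\
Let $X\subseteq V$ minimize $\theta\,\partial(X)+25\,\vol(X)-m(X)$.\\
Return $V'=V\setminus X$ with the weights $c_e/\ell_e$.\\
\bottomrule
\end{tabularx}
\caption{The reweighting procedure. It does not depend on $k$.}\label{fig:reweight}
\end{figure}

\begin{figure}[t]
\begin{tabularx}{\textwidth}{X}
\toprule
\textbf{Algorithm: Reweighted Greedy $k$-Clustering}\\
\textbf{Input:} graph $G$, integer $k$, number $\ain\in(0,1]$\\
\textbf{Output:} disjoint sets $B_1,\ldots,B_k$ and a partition $\{C_1,\ldots,C_k\}$\\
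\midrule
$H=\textbf{Reweight}\bigl(G,\ \ain/(C_0\sqrt\Lambda),\ C_0/(100\ain)\bigr)$\\
Let $U$ be the span of the first $k$ eigenvectors of $L_H$.\\
for $j=0,\ldots,k-1$\\
\qquad $V_j=V\setminus(B_1\cup\cdots\cup B_j)$, \quad $U_j=\{f\in U:\ip f{\one_{B_i}}=0\text{ for }i\le j\}$\\
\qquad $\F(u)=(f_1(u),\ldots,f_r(u))$, where $f_1,\ldots,f_r$ is an orthonormal basis of $U_j$\\
\qquad $P_v=\{u\in V_j:|\F(u)-\F(v)|\le|\F(v)|/100\}$ for $v\in V_j$\\
\qquad Let $P=P_v$ for a vertex $v\in V_j$ maximizing $\vol(P_v)\,|\F(v)|^2$.\\
\qquad Let $B_{j+1}\subseteq V_j$ minimize $\partial(B)+\frac{\ain}{4}\vol(B\triangle P)$.\\
Extend $B_1,\ldots,B_k$ arbitrarily to a partition $\{C_1,\ldots,C_k\}$.\\
\bottomrule
\end{tabularx}
\caption{The clustering algorithm. Here $C_0$ is a large absolute constant.}\label{fig:cluster}
\end{figure}

\subsection{Main Theorems}

\begin{theorem}[Cheeger and Buser inequalities after reweighting]\label{thm:reweight}
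Let $\alpha>0$, $\gamma=100\alpha\sqrt\Lambda$ and $0<\theta\le1/\gamma$. The graph $H$ returned in Figure~\ref{fig:reweight} has the following properties.
\begin{description}
\item{(i)} For every $k$, if $\rho_k\le\alpha$ then $\lambda_k(H)\le\gamma^2/16$.
\item{(ii)} Every $f$ that vanishes outside $V'$ satisfies
\[
\TV(f|f|)\le2\theta\,\En_H(f)+\frac{25}{\theta}\norm f^2 .
\]
\end{description}
\end{theorem}

The left side of (ii) uses the original weights. Suppose $\theta=1/\gamma$, and let $f\ge0$ be nonzero with $\En_H(f)\le\gamma^2\norm f^2$. Then $\TV(f^2)\le27\gamma\norm f^2$. The two sides are the integrals of $\partial(S)$ and of $27\gamma\,\vol(S)$ over the level sets $S=\{f^2>s\}$. So some level set has conductance at most $27\gamma$ in $G$.

\begin{theorem}[Recovery with a linear gap]\label{thm:main}
Let $\{A_1,\ldots,A_k\}$ be an $(\ain,\aout)$-strong partition of $G$ with
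\[
\ain\ge C_0\sqrt{\ln(n+1)}\;\aout ,
\]
and put $\xi=\aout/\ain$. After relabeling, the output in Figure~\ref{fig:cluster} satisfies
\[
\vol(A_i\triangle B_i)\le8\xi\,\vol(A_i)\quad\text{and}\quad\partial(B_i)\le4\aout\vol(A_i)\qquad\text{for every }i,
\]
and $\sum_i\vol(A_i\triangle C_i)\le8\xi\,\vol(V)$. The running time is polynomial in $n$ and $1/\ain$.
\end{theorem}

Neither the hypothesis nor the error depends on the smallest edge weight. The guarantee is therefore stable under adding a light edge, as requested in~\cite{DPRS}.

\paragraph*{Application to $k$-way conductance}
Theorem~\ref{thm:reweight} converts a higher-order Cheeger inequality~\cite{LOT} into a multiplicative approximation. We use the recent sharp form, which is the only deep result that we cite without proof. It is not needed for the two theorems above.

\begin{theorem}[Li~\cite{Li}]\label{thm:li}
There is an absolute constant $C$ such that every weighted graph without isolated vertices satisfies $\rho_k\le C\sqrt{\lambda_k\ln(k+1)}$, where $\lambda_k$ is the $k$-th smallest eigenvalue of its normalized Laplacian.
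\end{theorem}

\begin{corollary}\label{cor:kway}
Given $G$ and $2\le k\le n$ with $\rho_k>0$, one can compute in time polynomial in $n$ and $1/\rho_k$ a number $\alpha$ with
\[
\alpha/2<\rho_k\le O\bigl(\sqrt{\log n\log k}\bigr)\,\alpha .
\]
For $k=2$ one can also find sets attaining the upper bound, and Theorem~\ref{thm:li} is not needed.
\end{corollary}

The case $k=2$ is the approximation ratio of~\cite{ARV}, obtained here without a semidefinite program or a chaining argument. For general $k$ we claim only an estimate of the value. The proof does produce the $k$ sets from any algorithm that finds those of Theorem~\ref{thm:li}.

\section{Edge Lengths from PageRank}\label{sec:lengths}

In this section we show that the lengths in Figure~\ref{fig:reweight} are small on average and allow every sparse cut to be smoothed. We write $E(S)$ for the edges inside $S$ and $E_\partial(S)$ for the edges leaving it. The first lemma is the source of the logarithm.

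\begin{lemma}[Local entropy bound]\label{lem:entropy}
Let $\ell\ge1$ be any lengths and let $t>0$. Put $w_e=c_e/\ell_e$, $R=(I+tL_\ell)^{-1}$ and $\delta_e=\delta_e(R)$. For every $S\subseteq V$,
\[
t\sum_{e\in E(S)}w_e\delta_e^2\le2\Lambda\Bigl(\vol(S)+t\sum_{e\in E_\partial(S)}w_e\delta_e\Bigr).
\]
\end{lemma}

\begin{proof}
For $a\in V$ let $p_a(u)=R(u,a)$ and $g_a=\ln(1+np_a)$. Then $0\le g_a\le\Lambda$, $\sum_ap_a=1$ and $p_a+tL_\ell p_a=\one_{\{a\}}$. Taking the inner product of the last equation with $g_a\one_S$ gives
\[
t\,\En_\ell(p_a,g_a\one_S)=\ip{\one_{\{a\}}-p_a}{g_a\one_S}\le\Lambda\,d(a)\one_S(a).
\]
An edge leaving $S$ contributes at least $-\Lambda w_e|\nabla p_a(e)|$ to $\En_\ell(p_a,g_a\one_S)$. Summing over $a$, we obtain
\begin{equation}\label{eq:dissipation}
t\sum_{e\in E(S)}w_e\sum_a\nabla p_a(e)\nabla g_a(e)\le\Lambda\,\vol(S)+\Lambda t\sum_{e\in E_\partial(S)}w_e\delta_e .
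\end{equation}
For $x,y>0$, the logarithmic mean is at most the arithmetic mean, so
\[
(x-y)^2\le\frac{x+y}2\,(x-y)(\ln x-\ln y).
\]
For an edge $e=uv$, apply this with $x=p_a(u)+1/n$ and $y=p_a(v)+1/n$. The numbers $(x+y)/2$ sum to $2$ over $a$. By Cauchy--Schwarz, $\delta_e^2\le2\sum_a\nabla p_a(e)\nabla g_a(e)$. Substituting into \eqref{eq:dissipation} finishes the proof.
\end{proof}

We also need an identity for the smoothed function $Rx$. Since $x-Rx=tL_\ell Rx$,
\begin{equation}\label{eq:smooth}
t\,\En_\ell(Rx)+\norm{x-Rx}^2=\ip x{(I-R)x}=t\,\En_\ell(x,Rx).
\end{equation}

From now on $\kappa,t,\ell,m$ are as in Figure~\ref{fig:reweight}, and
\[
T=\Lambda\kappa=t/\kappa=1/(100\alpha).
\]
Note that $t=\gamma^{-2}$ and $T=\sqrt\Lambda/\gamma$.

\begin{lemma}[Smoothing]\label{lem:lengths}
Let $Q=\frac1N\sum_{j<N}R_j$.
\begin{description}
\item{(i)} If $A_1,\ldots,A_k$ are disjoint and $x=\sum_ia_i\one_{A_i}$, then
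\[
t\,\En_\ell(Qx)+\norm{x-Qx}^2\le3T\sum_ia_i^2\,\partial(A_i).
\]
\item{(ii)} Every $S\subseteq V$ satisfies $m(S)\le6\,\vol(S)+14\,T\,\partial(S)$.
\end{description}
\end{lemma}

Taking $S=V$ in (ii) shows that the $c$-weighted average length is at most $6$. Part (i) says that every set of conductance at most $\alpha$ is close to a function with Rayleigh quotient $O(1/t)=O(\alpha^2\log n)$. We first record what the iteration achieves on a single edge. All averages are over $j=0,\ldots,N-1$.

\begin{claim}\label{cl:edge}
Every edge satisfies $\avg_j\ell^j_e\le\ell_e\le M$ and $\avg_j\,t\delta^j_e/\ell^j_e\le3T$.
\end{claim}

\begin{proof}
Fix the edge and put $b^j=1+\kappa\delta^j\in[1,M]$. Then $\ell=\avg_jb^j\le M$, and $\ell^j\in[1,M]$ by induction. The update can be written as $b^j-\ell^j=(M+1)(\ell^{j+1}-\ell^j)$. The sum of the right side over $j$ is $(M+1)(\ell^N-1)\ge0$, which proves the first assertion.

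Let $s_j=b^j/\ell^j\in[0,M]$. Since $z\ln2\le\ln(1+z)\le z$ on $[0,1]$,
\[
\ln\frac{\ell^{j+1}}{\ell^j}=\ln\frac{1+s_j/M}{1+1/M}\ge\frac{s_j\ln2-1}{M}.
\]
The left sides sum to at most $\ln M\le N/M$. Hence $\avg_js_j\le2/\ln2<3$. Finally, $t\delta^j/\ell^j=T\kappa\delta^j/\ell^j\le Ts_j$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lengths}]
Both parts use the fact that $z^2/l$ is jointly convex in $(z,l)$ and decreasing in $l$, together with $\avg_j\ell^j\le\ell$.

For (i), we have $\ip x{(I-R_j)x}=\frac12\sum_{u,v}d(u)R_j(u,v)(x(u)-x(v))^2$. In the sum $x(u)-x(v)=\sum_ia_i(\one_{A_i}(u)-\one_{A_i}(v))$ at most two terms are nonzero. Therefore
\[
\ip x{(I-R_j)x}\le2\sum_ia_i^2\ip{\one_{A_i}}{(I-R_j)\one_{A_i}}
\le\sum_ia_i^2\sum_{e\in E_\partial(A_i)}c_e\,\frac{t\delta^j_e}{\ell^j_e}.
\]
The second step uses \eqref{eq:smooth} and $|\nabla(R_j\one_{A_i})(e)|\le\delta^j_e/2$. By convexity and \eqref{eq:smooth},
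\[
t\,\En_\ell(Qx)+\norm{x-Qx}^2\le\avg_j\Bigl(t\,\En_{\ell^j}(R_jx)+\norm{x-R_jx}^2\Bigr)=\avg_j\ip x{(I-R_j)x}.
\]
Claim~\ref{cl:edge} now gives (i).

For (ii), apply Lemma~\ref{lem:entropy} to each $\ell^j$, divide by $\Lambda$, and average. As $t/\Lambda=\kappa^2$ and $\kappa\avg_j\delta^j_e=\ell_e-1$, convexity and Claim~\ref{cl:edge} yield
\[
\sum_{e\in E(S)}c_e\frac{(\ell_e-1)^2}{\ell_e}\le2\,\vol(S)+6T\,\partial(S).
\]
Use $\ell_e\le2+(\ell_e-1)^2/\ell_e$ inside $S$, and $\ell_e\le1+2\kappa\le1+2T$ on its boundary. Then
\begin{align*}
m(S)&=2\sum_{e\in E(S)}c_e\ell_e+\sum_{e\in E_\partial(S)}c_e\ell_e\\
&\le4\sum_{e\in E(S)}c_e+4\,\vol(S)+12T\,\partial(S)+(1+2T)\,\partial(S).
\end{align*}
Since $4\sum_{e\in E(S)}c_e+\partial(S)\le2\,\vol(S)$, this proves (ii).
\end{proof}

The hypercube shows that no other choice of lengths allows a larger $t$, beyond a constant factor. The proof is in Appendix~\ref{app}.

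\begin{proposition}\label{prop:cube}
Let $G$ be the hypercube on $n=2^q$ vertices, whose coordinate halves have conductance $\alpha=1/q$. Let $\ell$ be lengths with average at most $a$. Suppose that for each coordinate half $S$ there is a function $y$ with $t\,\En_\ell(y)+\norm{y-\one_S}^2\le\vol(S)/4$. Then $t\le a/(2\alpha^2\log_2n)$.
\end{proposition}

\section{Spectral Concentration after Reweighting}\label{sec:conc}

We now add the pruning step. Comparing the minimizer $X$ with smaller sets gives the first half of Theorem~\ref{thm:reweight}, and comparing it with larger sets gives the second.

\begin{proof}[Proof of Theorem~\ref{thm:reweight}]
For (i), let $A_1,\ldots,A_k$ be disjoint nonempty sets of conductance at most $\alpha$, so that $T\partial(A_i)\le\vol(A_i)/100$. Compare $X$ with $X\setminus A_i$. Using $\partial(X\setminus A_i)\le\partial(X)+\partial(A_i)$, the bound $\theta\le T$ and Lemma~\ref{lem:lengths}(ii), we get
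\[
25\,\vol(X\cap A_i)\le m(A_i)+\theta\,\partial(A_i)\le6\,\vol(A_i)+15T\,\partial(A_i)\le6.15\,\vol(A_i).
\]
Thus $V'$ contains at least three quarters of the volume of each $A_i$.

Let $x=\sum_ia_i\one_{A_i}$ and $y=\one_{V'}\cdot Qx$. By Lemma~\ref{lem:lengths}(i), both $t\,\En_\ell(Qx)$ and $\norm{x-Qx}^2$ are at most $0.03\norm x^2$. Hence
\[
\norm y\ge\bigl(\sqrt{3/4}-\sqrt{0.03}\bigr)\norm x=\sqrt{0.48}\,\norm x,
\qquad
\En_H(y)\le\En_\ell(Qx)\le0.03\,\gamma^2\norm x^2 .
\]
The functions $y$ therefore form a $k$-dimensional space on which $\En_H(y)\le\gamma^2\norm y^2/16$. This proves (i).

For (ii), compare $X$ with $X\cup Z$, where $Z\subseteq V'$. This gives
\begin{equation}\label{eq:prune}
m(Z)+\theta\,c(Z,X)\le\theta\,c(Z,V'\setminus Z)+25\,\vol(Z).
\end{equation}
Put
\[
\mu=\sum_vm(v)f(v)^2,\qquad
b=\sum_{v\in V'}c(\{v\},X)f(v)^2,\qquad
D=\sum_{e\in E(V')}c_e\bigl|\nabla(f|f|)(e)\bigr|,
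\]
so that $\TV(f|f|)=D+b$. Integrate \eqref{eq:prune} over the sets $Z=\{f^2>s\}$, $s>0$. Since $|\nabla(f^2)|\le|\nabla(f|f|)|$, we obtain
\[
\mu+\theta b\le\theta D+25\norm f^2 .
\]
On an edge $e=uv$,
\[
|\nabla(f|f|)(e)|\le|\nabla f(e)|\,(|f(u)|+|f(v)|)\le\frac\theta{\ell_e}\nabla f(e)^2+\frac{\ell_e}{2\theta}\bigl(f(u)^2+f(v)^2\bigr).
\]
So $D\le\theta\En_H(f)+\mu/(2\theta)$. The two inequalities together give $\mu/2+\theta b\le\theta^2\En_H(f)+25\norm f^2$. Consequently
\[
D+b\le\theta\En_H(f)+\frac{\mu/2+\theta b}{\theta}\le2\theta\En_H(f)+\frac{25}\theta\norm f^2 .\qedhere
\]
\end{proof}

The next lemma says that the bottom eigenvectors of $H$ are nearly constant on the clusters. It plays the role of the concentration lemma in~\cite{DPRS}.

\begin{lemma}\label{lem:conc}
Assume the hypothesis of Theorem~\ref{thm:main}. Let $U$ be as in Figure~\ref{fig:cluster}, and let $W$ be the span of $\one_{A_1},\ldots,\one_{A_k}$. Then $\dim U=k$, and every $f\in U$ satisfies
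\[
\mathrm{dist}(f,W)^2\le\frac{5400}{C_0}\norm f^2 .
\]
\end{lemma}

\begin{proof}
The algorithm uses $\alpha=\ain/(C_0\sqrt\Lambda)\ge\aout$, so $\gamma=100\ain/C_0$ and $\theta=1/\gamma$. By Theorem~\ref{thm:reweight}(i), $U$ has dimension $k$ and $\En_H(f)\le\gamma^2\norm f^2$ on $U$. By part (ii), $\TV(f|f|)\le27\gamma\norm f^2$.

Let $a_i$ be a median of $f$ on $A_i$ with respect to $d$. Apply the internal conductance of $A_i$ to the level sets of $f|f|$ above and below $a_i|a_i|$, and integrate. This gives
\[
\TV(f|f|)\ge\ain\sum_i\sum_{v\in A_i}d(v)\,\bigl|f(v)|f(v)|-a_i|a_i|\bigr|
\ge\frac\ain2\Bigl\lVert f-\sum_ia_i\one_{A_i}\Bigr\rVert^2,
\]
because $\bigl|z|z|-a|a|\bigr|\ge(z-a)^2/2$ for all real $z,a$. Hence $\mathrm{dist}(f,W)^2\le(54\gamma/\ain)\norm f^2$.
\end{proof}

\section{From Concentration to Clustering}\label{sec:clust}

In this section we assume the hypothesis of Theorem~\ref{thm:main} and write $\beta=\ain/4$. Note that $\xi\le1/C_0$. We begin by finding in each cluster a large core that the correction step never splits.

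\begin{lemma}\label{lem:core}
Each cluster $A_i$ contains a set $K_i$ with the following properties.
\begin{description}
\item{(i)} $\vol(A_i\setminus K_i)\le4\xi\,\vol(A_i)$ and $\partial(K_i)\le2\aout\vol(A_i)$.
\item{(ii)} Let $K_i\subseteq Y\subseteq V$ and $P\subseteq V$. Any set $B$ that minimizes $\partial(B)+\beta\,\vol(B\triangle P)$ over $B\subseteq Y$ either contains $K_i$ or is disjoint from it.
\end{description}
\end{lemma}

\begin{proof}
Drop the index. Let $K$ minimize $\partial(K)+\beta\,\vol(K)$ over the subsets of $A$ with volume at least $\vol(A)/3$, and among the minimizers take one with the fewest vertices. Since $\vol(K)\ge\vol(A\setminus K)/2$, internal conductance and comparison with $A$ give
\[
2\beta\,\vol(A\setminus K)\le\partial(K)\le\partial(A)+\beta\,\vol(A\setminus K).
\]
So $\beta\,\vol(A\setminus K)\le\partial(A)$, and (i) follows.

Suppose $B$ splits $K$ into nonempty parts $Z,Z'$ with $\vol(Z)\le\vol(Z')$. By (i), $\vol(Z')\ge\vol(A)/3$. The choice of $K$ then gives $\partial(Z')>\partial(K)+\beta\,\vol(Z)$, that is,
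\[
c(Z,Z')>c(Z,V\setminus K)+\beta\,\vol(Z).
\]
Move $Z$ to the side of the cut that contains $Z'$. This saves $c(Z,Z')$ and costs at most the right side, which contradicts the minimality of $B$.
\end{proof}

We prove by induction that, after $j$ rounds and a relabeling of the clusters,
\begin{equation}\label{eq:inv}
\text{$B_i$ contains $K_i$ and meets no other core, and }\ \vol(A_i\triangle B_i)\le8\xi\,\vol(A_i),\quad\text{for all }i\le j.
\end{equation}
Let $J=\{j+1,\ldots,k\}$ index the remaining clusters. By \eqref{eq:inv}, their cores lie in $V_j$. The following lemma shows that the next ball identifies one of them.

\begin{lemma}\label{lem:ball}
Suppose \eqref{eq:inv} holds and $j<k$. Let $P$ be the ball chosen next, and put $x_l=\vol(P\cap A_l)/\vol(A_l)$. Then there is $i\in J$ with $x_i>0.9$, and $x_l<1/4$ for every other $l\in J$.
\end{lemma}

We first compare the embedding with an ideal one. Define $\F^*:V\to\mathbb{R}^J$ by $\F^*_l=\one_{A_l}/\sqrt{\vol(A_l)}$. Put $\sigma=10^{-5}$.

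\begin{claim}\label{cl:ideal}
If $C_0$ is large enough, then $U_j$ has an orthonormal basis indexed by $J$ whose embedding $\F$ satisfies
\begin{equation}\label{eq:op}
\norm{z\cdot\F-z\cdot\F^*}\le\sigma|z|\qquad\text{for all }z\in\mathbb{R}^J .
\end{equation}
\end{claim}

\begin{proof}
Let $f\in U_j$. Let $w=\sum_{i\le j}a_i\one_{A_i}$ be its projection onto the span of $\one_{A_1},\ldots,\one_{A_j}$, and let $w'=\sum_{i\le j}a_i\one_{B_i}$. Each vertex lies in one $A_i$ and in at most one $B_i$, so
\[
\norm{w-w'}^2\le2\sum_{i\le j}a_i^2\,\vol(A_i\triangle B_i)\le16\xi\norm w^2 .
\]
As $f\perp w'$, we have $\norm w^2=\ip f{w-w'}\le4\sqrt\xi\,\norm f\norm w$. Let $W_j$ be the span of the $\one_{A_l}$ with $l\in J$. Lemma~\ref{lem:conc} now gives
\[
\mathrm{dist}(f,W_j)^2=\mathrm{dist}(f,W)^2+\norm w^2\le\eps^2\norm f^2,\qquad\eps^2=5416/C_0 .
\]
Thus the projection from $U_j$ to $W_j$ is injective. Since $\dim U_j\ge k-j$, the two spaces have the same dimension, and all their principal angles $\varphi$ have $\sin\varphi\le\eps$. Matching the principal vectors defines an isometry $\Phi:W_j\to U_j$ with $\norm{\Phi g-g}\le\sqrt2\,\eps\norm g$, because $2-2\cos\varphi\le2\sin^2\varphi$. Take $\F_l=\Phi\F^*_l$, and choose $C_0$ so that $\sqrt2\,\eps\le\sigma$.
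\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:ball}]
The balls and their weights do not depend on the orthonormal basis, so we use the basis of Claim~\ref{cl:ideal}.

We first show that a heavy ball exists. Summing the square of \eqref{eq:op} over the coordinate vectors gives $\sum_ud(u)|\F(u)-\F^*(u)|^2\le\sigma^2|J|$. So some cluster $A_l$ with $l\in J$ contributes at most $\sigma^2$ to this sum. On $A_l$ the map $\F^*$ equals a fixed vector $p$ with $|p|^2=1/\vol(A_l)$. By Markov's inequality and Lemma~\ref{lem:core}, the set
\[
\{u\in K_l:|\F(u)-p|\le\sqrt\sigma\,|p|\}
\]
has volume at least $(1-\sigma-4\xi)\vol(A_l)$. It lies in the ball $P_u$ of each of its points $u$, because $2\sqrt\sigma\le(1-\sqrt\sigma)/100$. Let $v$ be the center chosen by the algorithm, and put $a=|\F(v)|$. We conclude that
\[
a^2\,\vol(P)\ge(1-\sigma-4\xi)(1-\sqrt\sigma)^2\ge0.99 .
\]

Let $z=\F(v)/a$. The function $z\cdot\F$ has norm $1$ and is at least $0.99a$ on $P$. Hence $\vol(P)\le1/(0.99a)^2$ and $\norm{\one_P\,(z\cdot\F)}\ge0.985$. By \eqref{eq:op},
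\[
\sum_{l\in J}x_lz_l^2=\norm{\one_P\,(z\cdot\F^*)}^2\ge(0.985-\sigma)^2>0.9 .
\]
As $|z|=1$, some $i\in J$ has $x_i>0.9$.

Finally, let $l\in J$ be any index with $x_l\ge1/4$. Then $\vol(A_l)\le4\,\vol(P)\le4.1/a^2$. Since $\norm{\F_l-\F^*_l}\le\sigma$, some $u\in P\cap A_l$ has
\[
\F_l(u)\ge(1-2\sigma)/\sqrt{\vol(A_l)}\ge0.48a .
\]
The image of $P$ has diameter at most $0.02a$, so $\F_l\ge0.46a$ throughout $P$. But $\F^*_l$ vanishes outside $A_l$. Therefore $\vol(P\setminus A_l)\le\sigma^2/(0.46a)^2<\vol(P)/2$. This can hold for only one index $l$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume \eqref{eq:inv}, let $i$ be given by Lemma~\ref{lem:ball}, and write $B=B_{j+1}$. By Lemma~\ref{lem:core}(ii), $B$ does not split any core $K_l$ with $l\in J$. Adding or removing all of $K_l$ changes $\partial(B)$ by at most $2\aout\vol(A_l)=8\xi\beta\,\vol(A_l)$. On the other hand, Lemmas~\ref{lem:core}(i) and~\ref{lem:ball} give
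\[
\vol(K_i\cap P)-\vol(K_i\setminus P)\ge0.7\,\vol(A_i),\qquad
\vol(K_l\setminus P)-\vol(K_l\cap P)\ge0.4\,\vol(A_l)
\]
for $l\in J\setminus\{i\}$. By minimality, $B$ contains $K_i$ and avoids these other cores. It avoids the earlier cores because $B\subseteq V_j$.

Thus $B$ contains at most half the volume of each cluster other than $A_i$. The internal conductance of those clusters gives $\partial(B)\ge\ain\vol(B\setminus A_i)$. Comparing $B$ with the feasible set $K_i$ gives
\[
\partial(B)\le\partial(K_i)+\beta\,\vol(B\setminus K_i)\le3\aout\vol(A_i)+\frac\ain4\vol(B\setminus A_i).
\]
These two bounds imply $\vol(B\setminus A_i)\le4\xi\,\vol(A_i)$, and then $\partial(B)\le4\aout\vol(A_i)$. Together with Lemma~\ref{lem:core}(i), this proves \eqref{eq:inv} for $j+1$.

At the end, every vertex of a core lies in the correct part $C_i$. The other vertices have total volume at most $4\xi\,\vol(V)$, and each is counted at most twice in $\sum_i\vol(A_i\triangle C_i)$. The running time is bounded in the next section.
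\end{proof}

\section{Implementation}\label{sec:impl}

The procedure in Figure~\ref{fig:reweight} inverts $N=O\bigl((1+1/\alpha)\log(2+1/\alpha)\bigr)$ matrices of order $n$. Both figures minimize objectives of the form ``a multiple of the cut weight plus a sum of vertex terms.'' Each such minimization is one minimum $s$--$t$ cut, and there are $k+1$ in total. The remaining work is one eigenspace computation and $k$ rounds of linear algebra. The number of arithmetic operations is therefore polynomial in $n$ and $1/\alpha$. For integer weights bounded by a polynomial in $n$, every nonzero conductance is at least $1/\mathrm{poly}(n)$.

Exact arithmetic is not essential. If each $\ell^{j+1}_e$ is rounded up by at most $1/(M+1)$ and capped at $M$, then Claim~\ref{cl:edge} holds with $\avg_j\ell^j_e\le2\ell_e$. This affects only the absolute constants. Exact eigenvectors are not needed either. Lemma~\ref{lem:conc} applies to any $k$-dimensional space on which $\En_H(f)\le\gamma^2\norm f^2$, and Theorem~\ref{thm:reweight}(i) leaves a factor of $16$ to spare.

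\section{Conclusion}

After a reweighting that knows nothing about the clusters, the Laplacian spectrum reflects conductance up to logarithmic factors, for every number of clusters. Spectral clustering then needs only a gap of order $\sqrt{\log n}$ between internal and external conductance.

We do not know whether a constant gap suffices for recovery in polynomial time. Proposition~\ref{prop:cube} shows that better lengths alone will not improve our smoothing argument. Uniform sparsest cut is NP-hard to approximate within any constant~\cite{OAIa}, and its standard semidefinite relaxation has a gap of nearly $\sqrt{\log n}$~\cite{OAIb}. However, neither result is stated for graphs that have a strong partition. It would also be useful to reduce the number of reweighting rounds to $\mathrm{polylog}(n)$.

\appendix
\section{Missing Proofs from Sections~\ref{sec:alg} and~\ref{sec:lengths}}\label{app}

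\begin{proof}[Proof of Corollary~\ref{cor:kway}]
Put $\tau=\ln(k+1)>1$. For $\alpha=1,\frac12,\frac14,\ldots$, run Figure~\ref{fig:reweight} with $\theta=1/(\gamma\sqrt\tau)$ and test whether $\lambda_k(H)\le\gamma^2$. Stop at the first failure and return the previous value of $\alpha$. By Theorem~\ref{thm:reweight}(i), the test passes whenever $\alpha\ge\rho_k$, and in particular for $\alpha=1$. So the returned value satisfies $\alpha/2<\rho_k$. It remains to show that a passed test implies $\rho_k=O(\gamma\sqrt\tau)$, which also bounds the running time.

It suffices to find $k$ nonzero, nonnegative functions on $V'$ with disjoint supports and $\En_H(f)=O(\gamma^2\tau)\norm f^2$. Indeed, Theorem~\ref{thm:reweight}(ii) then gives $\TV(f^2)=O(\gamma\sqrt\tau)\norm f^2$, so each function has a level set of conductance $O(\gamma\sqrt\tau)$ in $G$.

For $k=2$, take a second eigenvector $g$ that is orthogonal to the constants on $V'$. Its positive part satisfies $\En_H(g_+)\le\ip{g_+}{L_Hg}=\lambda_2(H)\norm{g_+}^2$, and so does its negative part. These are the required functions.

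For general $k$, let $s=1/(C_1\gamma^2\tau)$ for a large constant $C_1$, and let $R=(I+sL_H)^{-1}$. Form the bipartite graph on $V'\times\{0,1\}$ with weight $d(u)R(u,v)$ between $(u,0)$ and $(v,1)$. Its degrees are given by $d$, and its $k$-th eigenvalue is at most $1-1/(1+s\gamma^2)\le s\gamma^2$. By Theorem~\ref{thm:li}, it has $k$ disjoint nonempty sets of conductance at most $0.01$.

Consider one of them, with sides $Z^0,Z^1\subseteq V'$ and total volume $2\nu$. Put $x=(\one_{Z^0}+\one_{Z^1})/2$. Since $R$ is positive definite with norm at most $1$,
\[
\nu\ge\norm x^2\ge\ip x{Rx}\ge\ip{\one_{Z^0}}{R\one_{Z^1}}\ge0.99\nu .
\]
Hence $\vol(\{x=1\})=2\norm x^2-\nu\ge0.98\nu$. Identity \eqref{eq:smooth}, applied in $H$, gives $s\,\En_H(Rx)+\norm{x-Rx}^2\le0.01\nu$. The function $f=(Rx-\frac12)_+$ therefore satisfies
\[
\norm f\ge\bigl(\tfrac12\sqrt{0.98}-0.1\bigr)\sqrt\nu\ge0.39\sqrt\nu,
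\qquad
\En_H(f)\le0.01\nu/s\le C_1\gamma^2\tau\norm f^2 .
\]
The $k$ functions $x$ are nonnegative and sum to at most $1$, so the same holds for the functions $Rx$. At each vertex at most one of the latter exceeds $\frac12$. The $k$ functions $f$ thus have disjoint supports.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cube}]
The hypothesis is preserved when $\ell$ is composed with an automorphism of the cube. Since $\En_\ell(y)$ is jointly convex in $(y,\ell)$, it is also preserved when we average over all automorphisms. The cube is edge-transitive, so we may assume that all lengths equal some $a'\le a$.

Then $\one_S-\frac12$ is an eigenvector of $L_\ell$ with eigenvalue $\lambda=2/(a'q)$. The best function $y$ is $(I+tL_\ell)^{-1}\one_S$, and by \eqref{eq:smooth} its value is
\[
\frac{t\lambda}{1+t\lambda}\cdot\frac{\vol(S)}2 .
\]
This is at most $\vol(S)/4$ only if $t\lambda\le1$. Hence $t\le aq/2=a/(2\alpha^2\log_2n)$.
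\end{proof}

\end{document}
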